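\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Tt}{\mathbb T}
\newcommand{\Oo}{\mathcal O}
\newcommand{\ti}{\widetilde}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Invariance of plurigenera for rational quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dimension and the plurigenera of the maximal rationally connected quotient are constant in projective families of local complete intersections with canonical singularities. The proof rests on a lifting property for arcs. For general terminal singularities the statement is false, and even rational connectedness is not deformation invariant.
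\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\to S$ be a smooth projective family over a connected base. Siu proved that the plurigenera $P_m(X_t)$ do not depend on $t\in S$ (see \cite{Siu98,Siu02}). His theorem has been extended to fibers with canonical singularities (see \cite{Kaw99,Tak07}) and recently to K\"ahler families (see \cite{LPWZ26}). For uniruled fibers it gives no information, because all the plurigenera vanish.

Classification theory replaces a uniruled variety $V$ by its \emph{rational quotient} $R(V)$, the base of the maximal rationally connected fibration of a resolution of $V$ (see \cite{Cam92,KMM92}). This base is not uniruled by \cite{GHS03}, and the numbers $P_m(R(V))$ take the place of the plurigenera of $V$. Campana's refined Kodaira dimension is modeled on the same idea (see \cite{Cam95}). The question corresponding to Siu's theorem is whether these numbers are deformation invariant, and which singularities can be allowed. The two extreme cases are known for smooth families: Siu's theorem covers $\dim R(V)=\dim V$, and \cite{KMM92} covers $\dim R(V)=0$. We have not found the general question answered in the literature.

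The varieties $R(X_t)$ are only defined birationally, so they are not given as the fibers of a family. We recover their pluricanonical forms from holomorphic tensors on resolutions of the $X_t$. When the fibers are singular, these resolutions need not form a family either. Our first result shows that the tensors specialize all the same. We abbreviate ``local complete intersection'' to lci, and $\Tt$ stands for one of the functors $E\mapsto E^{\otimes m}$ and $E\mapsto S^m\Lambda^pE$.

\begin{theorem}\label{thm: tensors}
Let $\pi:X\to C$ be a flat projective morphism to a smooth curve whose fibers are lci varieties with canonical singularities. Let $H$ be a line bundle on $X$, and let $\mu_t:\ti X_t\to X_t$ be a resolution for each $t\in C$. Then for any $0\in C$ and for general $t\in C$,
\[
h^0(\ti X_0,\Tt\Omega_{\ti X_0}\otimes\mu_0^*H)\ \geq\ h^0(\ti X_t,\Tt\Omega_{\ti X_t}\otimes\mu_t^*H).
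\]
\end{theorem}

Takayama's theorem on degenerations \cite{Tak07} provides an inequality in the other direction. Together they answer the question.

\begin{theorem}\label{thm: main}
Let $\pi:X\to S$ be a flat projective morphism to a connected scheme of finite type over $\Cc$. Assume that the fibers are lci varieties with canonical singularities. Then
\[
\dim R(X_t)\quad\text{and}\quad P_m(R(X_t)),\ m\geq1,
\]
are independent of $t\in S$. In particular, if one fiber is rationally connected, then all the fibers are.
\end{theorem}

The proof identifies the rational quotient of a special fiber, and this gives

\begin{corollary}\label{cor: birational}
Let $X\to C$ and $X'\to C$ be two families as in Theorem \ref{thm: tensors}. Assume that the rational quotients of their geometric generic fibers are birational and have non-negative Kodaira dimension. Then $R(X_t)$ and $R(X'_t)$ are birational for every $t\in C$.
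\end{corollary}

The condition on the Kodaira dimension is automatic under the non-vanishing conjecture, whose proof has been announced in \cite{OAI26}. We do not use that work. For the specialization of the birational type of the fibers themselves, see \cite{KT19} for smooth families and \cite{Tot16} for its failure among terminal varieties.

Ordinary plurigenera are invariant for all canonical singularities, so one might expect the lci assumption to be removable. It is not.

\begin{theorem}\label{thm: example}
For every $n\geq5$, there is a flat projective family $X\to C$ of terminal $n$-folds over a smooth pointed curve $(C,0)$ such that $X_0$ is rationally connected, while $\dim R(X_t)=3$ and $P_3(R(X_t))=1$ for $t\neq0$. For $n\geq8$, the fibers can be chosen to be Gorenstein as well.
\end{theorem}

For smooth families, Theorem \ref{thm: tensors} is the usual semicontinuity theorem, and Theorem \ref{thm: main} then follows rather quickly from \cite{GHS03} and \cite{Tak07}. The new ingredient for singular families is Proposition \ref{prop: lifting}, which deforms an arc of the special fiber into the nearby fibers. It combines Musta\c t\u a's theorem on jet schemes \cite{Mus01} with Drinfeld's device of working modulo a power of a Weierstrass polynomial \cite{Dri02}. Jet schemes were applied earlier to inversion of adjunction on lci varieties in \cite{EM04}. Theorem \ref{thm: example} uses the principle of \cite{KL09} that a non-canonical quotient of a Calabi--Yau variety is uniruled.

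The paper is organized as follows. Section \ref{sec: 2} describes rational quotients in terms of tensors. Section \ref{sec: 3} proves the lifting property for arcs. Section \ref{sec: 4} studies limits of rational quotients. Section \ref{sec: 5} contains the proofs of the results stated above.

\section{Rational quotients}\label{sec: 2}

\subsection{Notation and conventions}
We work over $\Cc$. Varieties are irreducible and reduced, and resolutions are projective. We follow \cite{KM98} for singularities. The log discrepancy of a prime divisor $E$ over $V$ is denoted by $A_V(E)$.

For a projective variety $V$, the number $P_m(V)$ is the $m$-genus of a resolution. A point has $P_m=1$. We take $R(V)$ to be smooth and projective. The map $q:\ti V\dto R(V)$ from a resolution has rationally connected general fibers, and every rational curve which meets a very general fiber is contained in that fiber (see \cite[IV.5]{Kol96}). By \cite{GHS03}, $q$ is birationally the only map with rationally connected general fibers and non-uniruled base.

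We use the following results.

\begin{theorem}[\cite{GHS03}]\label{thm: GHS}
A projective morphism from a variety onto a smooth curve with rationally connected general fibers has a section.
\end{theorem}

\begin{theorem}[{\cite[\S1]{HM07}}]\label{thm: HM}
Let $V$ be a projective klt variety and $\mu:\ti V\to V$ be a resolution. Then the fibers of $\mu$ are rationally chain connected, and $\mu$ has a rational section over every curve in $V$. If $V$ is rationally chain connected, then it is rationally connected.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{Tak07}}]\label{thm: Tak}
Let $Y\to C$ be a surjective projective morphism with connected fibers from a smooth variety to a smooth curve. If $D_i$ are the reduced irreducible components of a fiber, then $\sum_iP_m(D_i)\leq P_m(Y_t)$ for general $t\in C$.
\end{theorem}

\begin{theorem}[\cite{Mus01}]\label{thm: Mus}
Let $V$ be an $n$-dimensional lci variety with canonical singularities. Then for each $k\geq 0$, the jet scheme $J_k(V)$ is irreducible of dimension $(k+1)n$.
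\end{theorem}

\subsection{Tensors and rational quotients}
Let $H$ be a line bundle on a projective variety $V$. A birational map between smooth projective varieties is defined in codimension one. Hence $H^0(\ti V,\Tt\Omega_{\ti V}\otimes\mu^*H)$ does not depend on the resolution $\mu:\ti V\to V$. The next lemma is a relative form of the vanishing of tensors on rationally connected manifolds, and the argument is standard (compare \cite{Cam95} and \cite[IV.3.8]{Kol96}).

\begin{lemma}\label{le: tensors}
Let $R=R(V)$ and $r=\dim R$.
\begin{enumerate}
\item For each $m\geq1$, we have $H^0(\ti V,S^m\Omega^r_{\ti V})\simeq H^0(R,mK_R)$.
\item If $p>r$, then $H^0(\ti V,S^m\Omega^p_{\ti V}\otimes\mu^*H)=0$ for $m\gg0$.
\item If $H$ is ample, then there is $k\geq 1$ such that $H^0(\ti V,S^m\Omega^r_{\ti V}\otimes\mu^*H^k)\neq0$ for all $m\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can assume that $q:\ti V\to R$ is a morphism. For (1) and (2), we can also assume that $r<\dim V$. Choose a family of curves $f:\Pp^1\to\ti V$ which sweeps out a dense subset of $\ti V$, such that each member is very free in a smooth fiber $F$ of $q$. In the exact sequence
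\[
0\to\Oo_{\Pp^1}^{\oplus r}\to f^*\Omega_{\ti V}\to f^*\Omega_F\to0,
\]
the last term is a sum of line bundles of negative degree. If $p>r$, then $f^*S^m\Omega^p_{\ti V}$ is therefore filtered by line bundles of degree $\leq-m$. This proves (2).

In the same way, $f^*(S^m\Omega^r_{\ti V}/q^*\Oo(mK_R))$ is filtered by line bundles of negative degree. Hence a section $\theta$ of $S^m\Omega^r_{\ti V}$ lies in $q^*\Oo(mK_R)$ along the smooth fibers. These fibers are projective and connected, so $\theta=q^*\alpha$ for a rational section $\alpha$ of $mK_R$.

We check that $\alpha$ is regular along a given prime divisor $D\subset R$. Let $B\subset R$ be a general complete intersection curve and $b\in B\cap D$. By Bertini's theorem, $q$ is transversal to $B$. By Theorem \ref{thm: GHS}, it has a section $\sigma$ over $B$. The image of $dq$ at $\sigma(b)$ contains $T_bB$ and is transversal to $T_bB$, so $q$ is a submersion at $\sigma(b)$. Pulling $\theta$ back by a local analytic section of $q$, we see that $\alpha$ is regular at $b$. This proves (1).

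As $R$ is not uniruled, $K_R$ is pseudo-effective by \cite{BDPP13}. By \cite[V.1.4]{Nak04}, there is a divisor $L$ on $R$ such that $H^0(R,mK_R+L)\neq0$ for all $m\geq1$. Since $\mu^*H$ is big, $\mu^*H^k\otimes\Oo(-q^*L)$ has a non-zero section for some $k$. Multiplying these sections, we get (3).
\end{proof}

\section{Lifting arcs}\label{sec: 3}

In this section, $\pi:X\to C$ is as in Theorem \ref{thm: tensors} and has relative dimension $n$. We also write $t$ for a local parameter of $C$ at $0$. Let $K\supset\Cc$ be an algebraically closed field.

\begin{proposition}\label{prop: lifting}
Let $\gamma:\Spec K[[s]]\to X_0$ be a $\Cc$-morphism which sends the generic point to the generic point. Then there are an integer $e\geq1$ and a $\Cc$-morphism
\[
\Gamma:\Spec K[[s,\tau]]\to X
\]
such that $\Gamma^*t=\tau^e$ and $\Gamma|_{\tau=0}=\gamma$.
\end{proposition}

\begin{remark}
The base change is needed. If $X=\{xy-z^2=t\}$ and $\gamma$ passes through the origin, then $\Gamma^*t\in(s,\tau)^2$, so $e\geq2$.
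\end{remark}

\subsection{A finite-dimensional approximation}
We can assume that $C$ is affine. Replacing $X$ by an affine neighborhood of the image of the closed point of $\Spec K[[s]]$, we can write
\[
X=\{f_1=\cdots=f_c=0\}\subset C\times\Aa^N,\qquad c=N-n.
\]
Set $f=(f_1,\ldots,f_c)$. Choose a $c\times c$ submatrix $J$ of $(\partial f_i/\partial x_j)$ such that $\delta=\det J$ does not vanish identically on $X_0$. Then $d=\ord_s\delta(\gamma)$ is finite. If $d=0$, then $\pi$ is smooth along $\gamma$ and the proposition holds with $e=1$. Assume that $d\geq1$.

Let $\mathcal D$ be the $K$-scheme of triples $(b,Q,x)$, where $b\in C_K$, $Q$ is a monic polynomial in $s$ of degree $d$, and $x$ is an $N$-tuple of polynomials in $s$ of degree $<2d$, such that
\begin{equation}\label{eq: D}
f(b,x)\equiv0\pmod{Q^2},\qquad\delta(b,x)\equiv0\pmod Q.
\end{equation}

\begin{lemma}\label{le: no vertical}
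No irreducible component of $\mathcal D$ is contained in the fiber $\mathcal D_0=\{b=0\}$.
\end{lemma}

\begin{proof}
The triples form a smooth variety of dimension $1+d+2dN$, and \eqref{eq: D} consists of $2dc+d$ equations. Hence each component of $\mathcal D$ has dimension at least $2dn+1$.

We stratify $\mathcal D_0$ by the multiplicities $d_1,\ldots,d_\ell$ of the distinct roots of $Q$. On a stratum, $Q$ depends on $\ell$ parameters. Fix $Q$. By the Chinese remainder theorem, the solutions of the first congruence form the variety $\prod_jJ_{2d_j-1}(X_0)_K$. The second congruence forces $\delta$ to vanish at the base point of each of these jets. By Theorem \ref{thm: Mus}, this condition defines a subset of dimension at most $2d_jn-1$ in the $j$-th factor. Thus the stratum has dimension at most
\[
\ell+\sum_{j=1}^\ell(2d_jn-1)=2dn.\qedhere
\]
\end{proof}

\subsection{Construction of the lift}

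\begin{proof}[Proof of Proposition \ref{prop: lifting}]
The triple $(0,s^d,\gamma\bmod s^{2d})$ is a $K$-point of $\mathcal D$. By Lemma \ref{le: no vertical}, it lies on an irreducible curve which is not contained in $\mathcal D_0$. A branch of the normalization of this curve gives a $K[[\tau]]$-point $(b,Q,x)$ of $\mathcal D$ which reduces to the above triple at $\tau=0$. We choose the parameter so that $b^*t=\tau^e$, and we omit $b$ from the notation.

Let $A=K[[s,\tau]]$. Write $\gamma-x|_{\tau=0}=s^{2d}u$ with $u\in K[[s]]^N$, and replace $x$ by $x+Q^2u\in A^N$. Then \eqref{eq: D} still holds, and $x|_{\tau=0}=\gamma$. The element $\delta(x)/Q\in A$ is a unit because it reduces to $\delta(\gamma)/s^d$. The vector $f(x)/Q^2\in A^c$ reduces to $f(\gamma)/s^{2d}=0$. Therefore,
\[
f(x)=\delta(x)^2a\quad\text{with}\quad a\in\tau A^c.
\]

We finish by Newton's method. For $v\in A^c$, let $x'$ be obtained from $x$ by adding $\delta(x)\operatorname{adj}(J(x))v$ to the $c$ coordinates which correspond to $J$. Taylor expansion gives
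\[
f(x')=\delta(x)^2\bigl(a+v+G(v)\bigr),
\]
where $G$ is a polynomial map over $A$ with no constant or linear terms. The map $v\mapsto-a-G(v)$ is a contraction of $\tau A^c$ for the $\tau$-adic metric. For its fixed point, we have $f(x')=0$ and $x'\equiv x\pmod\tau$. Hence $x'$ defines $\Gamma$.
\end{proof}

\section{Limits of rational quotients}\label{sec: 4}

\subsection{The relative rational quotient}\label{subsec: relative}
Let $X\to C$ be a flat projective family of $n$-dimensional canonical varieties over a smooth curve, and fix $0\in C$. The lci condition is not needed in this section.

After a finite base change, the rational quotient of the geometric generic fiber is defined over $\Cc(C)$. It gives a dominant rational map $\rho:X\dto Y$ over $C$, where $Y$ is smooth and $Y\to C$ is projective with connected fibers. For very general $t$, the variety $Y_t$ is birational to $R(X_t)$. Let $r=\dim Y_t$.

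The valuation $\ord_{X_0}$ is non-trivial on $\Cc(C)$, hence on $\Cc(Y)$. Let $k$ be the residue field of its restriction to $\Cc(Y)$. Then
\[
\operatorname{trdeg}(\Cc(X_0)/k)\leq\operatorname{trdeg}(\Cc(X)/\Cc(Y))=n-r,
\]
so $\operatorname{trdeg}(k/\Cc)\geq r=\dim Y-1$. By \cite[Lemma 2.45]{KM98}, after blowing up $Y$ over $0$, we can assume that the center of this valuation is an irreducible component $D$ of $Y_0$. Thus $\rho$ induces a dominant rational map
\[
\rho_0:X_0\dto D.
\]

\subsection{Comparison with the special fiber}

\begin{lemma}\label{le: limit}
We have $\dim R(X_0)\leq r$. If equality holds, then $R(X_0)$ is birational to $D$.
\end{lemma}

\begin{proof}
Take a resolution $\alpha:W\to X$ such that $\beta=\rho\circ\alpha$ is a morphism. The general fiber of $\beta$ is rationally connected, and $\beta$ is flat over the generic point of the divisor $D$. Hence $\beta^{-1}(z)$ is rationally chain connected for general $z\in D$ (see \cite[IV.3.5]{Kol96}). Its image under $\alpha$ is contained in $X_0$.

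Let $\mu:\ti X_0\to X_0$ be a resolution and $q:\ti X_0\dto R(X_0)$ be the rational quotient. Let $U\subset X_0$ be a dense open set over which $\mu$ is an isomorphism and on which $\rho$ and $q$ are defined. Take a very general $x\in U$ and any $x'\in U$ with $\rho(x')=\rho(x)$. Both points belong to $\alpha(\beta^{-1}(\rho(x)))$, so a chain of rational curves in $X_0$ joins them. By Theorem \ref{thm: HM}, each curve of the chain lifts to $\ti X_0$, and consecutive lifts can be joined by chains in the fibers of $\mu$. As $x$ is very general, it follows that $q(x')=q(x)$.

Hence $q$ factors rationally through $\rho_0$, that is,
\[
\Cc(R(X_0))\subset\Cc(D)\subset\Cc(X_0).
\]
This gives the inequality. The second claim holds because $\Cc(R(X_0))$ is algebraically closed in $\Cc(X_0)$.
\end{proof}

\section{Specialization of tensors and invariance of plurigenera}\label{sec: 5}

\subsection{Regularity of the limit tensor}
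Let $\pi:X\to C$ and $H$ be as in Theorem \ref{thm: tensors}. Let $\eta\in C$ and $\xi\in X_0$ be the generic points, and let $W\to X$ be a resolution. Note that $\pi$ is smooth at $\xi$. We regard the elements of
\[
\mathcal V=H^0(W_\eta,\Tt\Omega_{W_\eta/\eta}\otimes H)
\]
as rational sections of $\Tt\Omega_{X/C}\otimes H$.

\begin{lemma}\label{le: regular}
Suppose that $\theta\in\mathcal V$ is regular at $\xi$. Then its restriction $\theta_0$ to $X_0$ is a regular section of $\Tt\Omega_{\ti X_0}\otimes\mu_0^*H$.
\end{lemma}

\begin{proof}
It is enough to show that $\theta_0$ is regular along each prime divisor $E\subset\ti X_0$. Choose a uniformizer $s\in\Oo_{\ti X_0,E}$, and elements $y_1,\ldots,y_{n-1}\in\Oo_{\ti X_0,E}$ which restrict to a transcendence basis of $\Cc(E)$. Then $ds,dy_1,\ldots,dy_{n-1}$ is a basis of $\Omega_{\ti X_0}$ at the generic point of $E$. The completion of $\Oo_{\ti X_0,E}$ has a coefficient field which contains the $y_i$. If $K$ is an algebraic closure of this field, we get a local embedding $\Oo_{\ti X_0,E}\subset K[[s]]$, and thus an arc $\gamma:\Spec K[[s]]\to X_0$.

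Let $A=K[[s,\tau]]$, and let $\Gamma:\Spec A\to X$ be the lift given by Proposition \ref{prop: lifting}. We trivialize $H$ on an open set containing the image of $\Gamma$. The prime $(\tau)$ maps to $\xi$ and $\Gamma^*t\neq0$, so $\Gamma$ is dominant.

The derivations $\partial/\partial y_i$ of $\Cc(y_1,\ldots,y_{n-1})$ extend uniquely to $K$. We let them act on $A$ through the coefficients. These derivations and $\partial/\partial s$ annihilate $\Cc[[\tau]]$, which contains the image of $\Oo_{C,0}$. Hence they define a homomorphism
\[
\Gamma^*\Omega_{X/C}\to M:=A\,ds\oplus A\,dy_1\oplus\cdots\oplus A\,dy_{n-1}.
\]
Let $\Gamma^*\theta\in\Tt M\otimes_A\operatorname{Frac}(A)$ be the image of $\theta$.

We claim that $\Gamma^*\theta$ is regular at each height one prime $\mathfrak p\subset A$. For $\mathfrak p=(\tau)$, this is the assumption on $\theta$. For any other $\mathfrak p$, the element $\Gamma^*t=\tau^e$ is a unit of the discrete valuation ring $A_{\mathfrak p}$. Hence $\Spec A_{\mathfrak p}$ maps dominantly to $X_\eta$, and this map lifts to $W_\eta$ by the valuative criterion of properness. The above derivations preserve $A_{\mathfrak p}$, so regular relative tensors on $W_\eta$ pull back to $\Tt M\otimes_AA_{\mathfrak p}$. This proves the claim.

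As $A$ is normal and $\Tt M$ is free, we get $\Gamma^*\theta\in\Tt M$. The derivations commute with reduction modulo $\tau$. Therefore, the coefficients of $\theta_0$ with respect to $ds,dy_1,\ldots,dy_{n-1}$ are the reductions of those of $\Gamma^*\theta$. They lie in $K[[s]]\cap\Cc(X_0)=\Oo_{\ti X_0,E}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: tensors}, Theorem \ref{thm: main} and Corollary \ref{cor: birational}}

\begin{proof}[Proof of Theorem \ref{thm: tensors}]
For general $t$, the fiber $W_t$ is a resolution of $X_t$. By generic base change, the right-hand side of the inequality equals $\dim_{\Cc(C)}\mathcal V$.

Let $X^\circ$ be the smooth locus of $X\times_C\Spec\Oo_{C,0}$ over $\Oo_{C,0}$. The total space is normal, and the complement of $X^\circ$ has codimension at least two. Hence
\[
\mathcal M=H^0(X^\circ,\Tt\Omega_{X/C}\otimes H)
\]
is the module of sections of a coherent reflexive sheaf on a projective $\Oo_{C,0}$-scheme. It is therefore finitely generated and free. The morphism $W_\eta\to X_\eta$ is an isomorphism over the points of codimension one, so $\mathcal V\subset\mathcal M\otimes\Cc(C)$. Thus $\mathcal L=\mathcal V\cap\mathcal M$ is free of rank $\dim_{\Cc(C)}\mathcal V$.

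If $\theta\in\mathcal L$ restricts to zero on $X_0$, then $\theta/t\in\mathcal L$. By Lemma \ref{le: regular}, restriction gives an injection
\[
\mathcal L/t\mathcal L\hookrightarrow H^0(\ti X_0,\Tt\Omega_{\ti X_0}\otimes\mu_0^*H).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Any two closed points of $S$ are joined by a chain of curves. Hence we can assume that $S=C$ is a smooth curve, and it suffices to compare a given fiber $X_0$ with a very general fiber $X_t$. We make a finite base change and use the notation of Section \ref{subsec: relative}.

Let $H$ be a relatively ample line bundle. As $t$ is very general, Theorem \ref{thm: tensors} holds at $t$ for all the functors $S^m\Lambda^r$ and all the powers of $H$ at once. By Lemma \ref{le: tensors} (3) for $X_t$, there is thus an integer $k$ such that
\[
H^0(\ti X_0,S^m\Omega^r_{\ti X_0}\otimes\mu_0^*H^k)\neq0\quad\text{for all }m\geq1.
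\]
By Lemma \ref{le: tensors} (2), we have $\dim R(X_0)\geq r$. Lemma \ref{le: limit} now shows that $\dim R(X_0)=r$ and that $R(X_0)$ is birational to $D$.

Lemma \ref{le: tensors} (1) therefore applies to $X_0$ and $X_t$ with the same $r$. By Theorem \ref{thm: tensors} and Theorem \ref{thm: Tak},
\begin{equation}\label{eq: chain}
P_m(Y_t)=h^0(\ti X_t,S^m\Omega^r_{\ti X_t})\leq h^0(\ti X_0,S^m\Omega^r_{\ti X_0})=P_m(D)\leq P_m(Y_t).
\end{equation}
Hence $P_m(R(X_0))=P_m(R(X_t))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: birational}]
Fix $0\in C$. After a finite base change, we can use the same $Y$ for both families. We choose it so that $X_0$ and $X'_0$ dominate components $D$ and $D'$ of $Y_0$. By the previous proof, these are birational to $R(X_0)$ and $R(X'_0)$ respectively. Take $m$ with $P_m(Y_t)>0$. By \eqref{eq: chain}, we have $P_m(D)=P_m(D')=P_m(Y_t)$. If $D\neq D'$, this contradicts Theorem \ref{thm: Tak}.
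\end{proof}

\subsection{Further discussions}
The following classical example shows that canonical singularities cannot be replaced by log canonical ones in Theorem \ref{thm: main}.

\begin{example}
Let smooth cubic surfaces $X_t$ degenerate to the cone $X_0$ over a smooth plane cubic. Then $R(X_t)$ is a point and $R(X_0)$ is an elliptic curve.
\end{example}

Without the lci assumption, the dimension can jump in the opposite direction. We first construct the base of the fibration. In $\Pp(1,1,1,1,2)$ with coordinates $w,x_1,x_2,y,z$, consider the sextics
\[
V_t=\{tw^6+w^3yz+x_1^6+x_2^6+y^6+z^3=0\}.
\]
They avoid the singular point of the ambient space, and $K_{V_t}\sim0$. Let $\zeta=e^{2\pi i/3}$. The group $G=\langle g\rangle$ of order $3$ acts on each $V_t$ by
\[
g(w,x_1,x_2,y,z)=(w,\zeta x_1,\zeta x_2,\zeta^2y,\zeta z).
\]

A singular point of $V_0$ satisfies
\[
x_1=x_2=w^2yz=w^3z+6y^5=w^3y+3z^2=0,
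\]
so it is $P=[1:0:0:0:0]$. The section $x_2=0$ has an $A_5$ singularity at $P$. Thus $P$ is an isolated cDV point, and $V_0$ is terminal (see \cite{Rei87}). The base locus $\{w=0\}\cap V_0$ of the pencil lies in the smooth locus of every $V_t$. By Bertini's theorem, there is a Zariski open set $0\in C\subset\Aa^1$ such that $V_t$ is smooth for $t\in C\setminus\{0\}$. Set $Z_t=V_t/G$.

\begin{lemma}\label{le: base}
For $t\in C\setminus\{0\}$, we have $P_3(Z_t)=1$. The variety $Z_0$ is rationally connected.
\end{lemma}

\begin{proof}
Apart from $P\in V_0$, the fixed points of $g$ on $V_t$ are the six points with $w=y=z=0$ and the three points with $w=x_1=x_2=0$. Each of these nine points has local coordinates of weights $1,2,2$. The ages of $g$ and $g^2$ there are $5/3$ and $4/3$. By the Reid--Tai criterion (see \cite{Rei87}), $Z_t$ is terminal away from the image of $P$. Moreover, every $Z_t$ is klt and $3K_{Z_t}\sim0$. This proves the first claim.

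Let $V'\to V_0$ be the weighted blow-up of $P$ with weights $(1,1,2,4)$ on $(x_1,x_2,y,z)$. Its exceptional divisor $E'=\{yz+x_1^6+x_2^6=0\}$ is irreducible and reduced, and $A_{V_0}(E')=8-6=2$. These weights are congruent to those of $g$ modulo $3$, so $g$ fixes $E'$ pointwise. The image $E$ of $E'$ in $Z'=V'/G$ therefore satisfies $A_{Z_0}(E)=2/3$, and $K_{Z'}\equiv-\frac13E$. By \cite{MM86}, applied to general complete intersection curves in $Z'$, the variety $Z_0$ is uniruled.

On a resolution $\ti Z_0$, a general member of a covering family of rational curves is $K_{\ti Z_0}$-negative. As $K_{Z_0}\equiv0$, it meets an exceptional divisor of negative discrepancy. All such divisors lie over the image of $P$. Hence a general point of $Z_0$ is joined to the image of $P$ by a rational curve. By Theorem \ref{thm: HM}, $Z_0$ is rationally connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: example}]
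Let $g$ act on $F=\Pp^2$ with weights $(0,1,2)$, or on $F=\Pp^5$ with weights $(0,0,0,1,1,2)$. The varieties
\[
X_t=(V_t\times F)/G
\]
form a flat projective family over $C$, because taking invariants is exact and commutes with base change. The general fiber of $X_t\to Z_t$ is $F$. By Lemma \ref{le: base}, $R(X_t)$ is birational to $Z_t$ for $t\neq0$. By the same lemma and \cite{GHS03}, $X_0$ is rationally connected.

We show that $X_t$ is terminal. Let $\Lambda\subset F$ be a component of the fixed locus. In a standard affine chart, it is cut out by coordinates $u_j$ on which a given generator of $G$ acts by $\zeta^{a_j}$, where $a_j\in\{1,2\}$. For $F=\Pp^2$, we always have $\sum a_j=3$. For $F=\Pp^5$, the sums along the three components are $4,7,7$ for $g$ and $5,5,8$ for $g^2$. In all cases, $\sum a_j\geq3$.

Let $E$ be an exceptional divisor over $X_t$, and let $E'$ be a divisor over $V_t\times F$ which lies above $E$ with ramification index $e\in\{1,3\}$. The action is free in codimension one, so
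\[
A_{V_t\times F}(E')=eA_{X_t}(E).
\]
If $e=1$, then $A_{X_t}(E)>1$ because $V_t\times F$ is terminal and $E'$ is exceptional. If $e=3$, then the center of $E'$ lies in $\{v\}\times\Lambda$ for a fixed point $v\in V_t$ and some $\Lambda$. Take the generator of $G$ which acts on a uniformizer of $E'$ by $\zeta$. Then $\ord_{E'}u_j$ is positive and congruent to $a_j$ modulo $3$. The pair $(V_t\times F,\sum_j\{u_j=0\})$ is log canonical, and all its log canonical centers dominate $V_t$. Hence
\[
A_{V_t\times F}(E')>\sum_j\ord_{E'}u_j\geq\sum_ja_j\geq3,
\]
and again $A_{X_t}(E)>1$.

At each fixed point of $V_t$, including $P$, the element $g$ acts on a local generator of $K_{V_t}$ with weight $5$. For $F=\Pp^5$, the weight on a local generator of $K_{V_t\times F}$ is thus $9$ or $12$. Hence $K_{X_t}$ is Cartier. Terminal singularities are Cohen--Macaulay, so $X_t$ is Gorenstein.

This proves the terminal case for $n=5$ and the Gorenstein case for $n=8$. Products with projective spaces give the higher dimensions.
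\end{proof}

In these families, $S^3\Omega^3_{\ti X_t}$ has a non-zero section for $t\neq0$ and none for $t=0$. Hence Theorem \ref{thm: tensors} and Proposition \ref{prop: lifting} also fail for Gorenstein terminal singularities. We do not know whether the bounds on $n$ in Theorem \ref{thm: example} are optimal.

\end{document}
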